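\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\Kos}{\mathcal C}
\newcommand{\hKos}{\widehat{\mathcal C}}
\newcommand{\E}{\mathcal E}
\newcommand{\Gen}{\mathcal G}
\newcommand{\Rmax}{R_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ima}{\operatorname{Im}}

\begin{document}

\title[$K$-theory in higher rank]
{The $K$-theory of higher rank Cuntz-Krieger algebras for infinite matrices}
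\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the $K$-theory formula of Exel and Laca from one shift to $k$ commuting shifts. The extended formula holds at a prime $p$ whenever $k\le 2p-2$, and this bound is sharp for every $p$. We also show that the $K$-theory of a $3$-graph algebra can depend on the factorization rules, and that for graphs with one vertex it never does.
\end{abstract}

\maketitle

\section*{Introduction}

For a finite $0$-$1$ matrix $A$, Cuntz \cite{Cu} identified $K_1(\OO_A)$ and $K_0(\OO_A)$ with the kernel and cokernel of $I-A^t$. Exel and Laca \cite[Theorem 4.5]{EL2} proved the same for a matrix with no zero rows over an arbitrary set $\Gen$, using the map
\[
I-A^t:\ \textstyle\bigoplus_{\Gen}\Z\longrightarrow \mathfrak R_A ,
\]
where $\mathfrak R_A$ is the ring of functions on $\Gen$ generated by the rows of $I$ and $A$. Katsura's exact sequence \cite{Ka} has since covered all the algebras built in this way from a single shift.

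With $k$ commuting shifts, the natural replacement for kernel and cokernel is the homology $H_0,\dots,H_k$ of the Koszul complex of $I-A_1^t,\dots,I-A_k^t$. The expected formula is
\begin{equation}\tag{$*$}\label{star}
K_0\cong H_0\oplus H_2\oplus\cdots,\qquad K_1\cong H_1\oplus H_3\oplus\cdots .
\end{equation}
For $k=2$ it was proved for finite and row-finite matrices in \cite{RS,Ev}, and for everywhere defined shifts in \cite{FKPS}. It also holds for products of Cuntz-Krieger algebras \cite{Ma16} and for free actions of $\Z^3$ on the Cantor set \cite{Ma26}. In arbitrary rank it holds rationally, by a theorem of Proietti and Yamashita \cite{PY2}. Integrally one has spectral sequences and chains of exact sequences \cite{Ev,PY1,LM}, which leave differentials and extensions undetermined. Formula \eqref{star} is a case of Matui's HK conjecture. That conjecture fails for general ample groupoids \cite{Sca,De}, but to our knowledge it has remained open for $k$-graphs with $k\ge3$.

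In this paper we determine, for each rank, the exact set of primes at which \eqref{star} is always valid. The shifts need only be partially defined, so that infinite rows are allowed, and the Koszul complex is formed over a ring of rows which generalizes $\mathfrak R_A$. We prove the following.
\begin{enumerate}
\item[(a)] In rank $k$, formula \eqref{star} holds after inverting the primes $p\le (k+1)/2$ (Theorem \ref{main}). For $k\le2$ nothing is inverted, and the case $k=1$ contains the theorem of Exel and Laca.
\item[(b)] None of these primes can be spared. For each $p\le(k+1)/2$ there are two finite $k$-graphs with the same matrices whose algebras are simple and purely infinite and have different $K$-theory at $p$ (Theorem \ref{sharp}). So HK fails for $3$-graphs, and at these primes there is no formula in terms of the matrices alone.
\item[(c)] For a finite $k$-graph with one vertex and at least two edges of each colour, \eqref{star} holds integrally in every rank. If the algebra is simple, it is a tensor product of Cuntz algebras (Theorem \ref{onevertex}).
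\end{enumerate}

Barlak, Omland and Stammeier \cite[Conjecture 5.11]{BOS}, following a suggestion of Sims, conjectured that such algebras do not depend on the factorization rules. The conjecture has been considered both for general $k$-graphs \cite{FGS} and for those with one vertex \cite{BG}; the arithmetic case that motivated it was settled in \cite{BKT}. By (b) and (c), the general form is false and the one-vertex form is true.

The proofs of (a) and (c) rest on an integral description of the $K$-theory as the $KU$-homology of a spectrum (Theorem \ref{spectrum}). The passage to an AF core with an action of $\Z^k$ is the method of \cite{KP,Ev,FKPS}. The spectrum that we attach to the core is the one introduced by Li \cite{Li}, and spectrum-level methods were applied to the rational HK conjecture in \cite{PY2}.

\section{Preliminaries.}

Let $\eps_1,\dots,\eps_k$ be the standard basis of $\N^k$, where $k\geq1$. For $F\subset\{1,\dots,k\}$ put $\eps_F=\sum_{i\in F}\eps_i$, and for $n\in\Z^k$ put $|n|=\sum_i n_i$.

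\begin{definition}
A \emph{system of rank $k$} is a totally disconnected locally compact Hausdorff space $\Omega$, with open sets $U^n\subset\Omega$ and local homeomorphisms $\sigma^n:U^n\to\Omega$ for $n\in\N^k$, such that
\begin{enumerate}
\item[(i)] $\sigma^0=\mathrm{id}_\Omega$ and $\sigma^m\sigma^n=\sigma^{m+n}$ as partial maps, and
\item[(ii)] $U^m\cap U^n=U^{m\vee n}$.
\end{enumerate}
Its algebra is $\OO_\sigma=C^*(G_\sigma)$, where
\[
G_\sigma=\{(x,m-n,y): x\in U^m,\ y\in U^n,\ \sigma^mx=\sigma^ny\}
\]
is the Deaconu-Renault groupoid with its usual \'etale topology \cite{RW}.
\end{definition}

No countability is assumed. Write $U_F=U^{\eps_F}$ and $U_i=U^{\eps_i}$, so that $U_F=\bigcap_{i\in F}U_i$. For $U$ open, $C_c(U,\Z)$ denotes the locally constant integer functions on $\Omega$ with compact support in $U$. Define
\[
T^n:C_c(U^n,\Z)\to C_c(\Omega,\Z),\qquad (T^nf)(y)=\sum_{\sigma^nx=y}f(x),
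\]
and put $T_i=T^{\eps_i}$. By (i), $T^mT^n=T^{m+n}$ on $C_c(U^{m+n},\Z)$, and $T_i$ maps $C_c(U_F,\Z)$ into $C_c(U_{F\setminus i},\Z)$ for $i\in F$.

We write $\Sph$ for the sphere spectrum and $KU$ for the periodic complex $K$-theory spectrum, and we use four known facts.
\begin{enumerate}
\item[(K1)] There is a functor $K$ from $C^*$-algebras to $KU$-module spectra whose homotopy groups are the usual $K$-groups. It is homotopy invariant, preserves filtered colimits, and takes short exact sequences to fibre sequences \cite[Section 2.2]{BLP}.
\item[(K2)] For unital $D$, the group completion of the groupoid of finitely generated projective $D$-modules maps to $K(D)$ by a natural map of spectra, which is the identity on $K_0(D)$. This is the comparison map from algebraic $K$-theory \cite{Ro}.
\item[(K3)] The group completion of the groupoid of finite sets, under disjoint union, is $\Sph$ (Barratt-Priddy-Quillen; see \cite{Seg}).
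\item[(K4)] For $t>0$ the group $\pi_t\Sph$ is finite, and it has no $p$-torsion if $t<2p-3$ \cite{Ser}.
\end{enumerate}

\section{Rings of rows and their Koszul complexes.}

For a subring $R\subset C_c(\Omega,\Z)$ put $R_F=R\cap C_c(U_F,\Z)$; thus $R_\emptyset=R$.

\begin{definition}
A \emph{row ring} for $\sigma$ is a subring $R\subset C_c(\Omega,\Z)$, additively generated by characteristic functions, such that
\begin{enumerate}
\item[(R1)] each $U_i$ is a union of sets $W$ with $1_W\in R$;
\item[(R2)] $T_iR_{\{i\}}\subset R$ for each $i$; and
\item[(R3)] $C_c(\Omega,\Z)$ is additively generated by the functions $g$ for which there is $n\in\N^k$ with $g\in C_c(U^n,\Z)$ and $T^ng\in R$.
\end{enumerate}
Its \emph{Koszul complex} $\Kos(R)$ has $\Kos_q(R)=\bigoplus_{|F|=q}R_F$. Writing $f[F]$ for $f\in R_F$ placed in the summand $F$, the differential is
\[
\partial f[F]=\sum_{i\in F}\epsilon(i,F)\,(f-T_if)[F\setminus i],
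\qquad \epsilon(i,F)=(-1)^{\#\{j\in F:\,j<i\}} .
\]
We denote its homology by $H_q(R)$.
\end{definition}

The ring $\Rmax=C_c(\Omega,\Z)$ is always a row ring, but there are usually much smaller ones.

\begin{example}\label{exEL}
Let $A$ be a $0$-$1$ matrix over $\Gen$ with no zero rows. In the notation of \cite{EL1,EL2}, take $\Omega=\Omega_A$, $U_1=\bigsqcup_{x\in\Gen}\Delta_x$, and $\sigma\xi=x^{-1}\xi$ for $\xi\in\Delta_x$. Then $G_\sigma$ is the groupoid of the partial action of the free group on $\Omega_A$, and $\OO_\sigma=\OO_A$ \cite{Re}.

By \cite[Proposition 3.5]{EL2}, $\mathfrak R_A$ is the ring $R$ generated by the functions $P_x=1_{\Delta_x}$ and $Q_x=T_1P_x$. Its elements are constant on each $\Delta_x$, so $R_{\{1\}}=\bigoplus_x\Z P_x$. This gives (R1) and (R2). The group $C_c(\Omega_A,\Z)$ is spanned by $R$ and the functions $S_\mu Q_XS_\mu^*$, where $X$ contains the last letter of the admissible word $\mu$ \cite[Propositions 4.2 and 4.4]{EL2}. Since $T^{|\mu|}$ maps such a function to $Q_X=\prod_{x\in X}Q_x$, (R3) holds too. The Koszul complex is $I-A^t:\bigoplus_\Gen\Z\to\mathfrak R_A$.
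\end{example}

\begin{example}\label{exgraph}
Let $\Lambda$ be a finitely aligned $k$-graph, and let $\sigma$ be the shift on its boundary path space. Then $\OO_\sigma=C^*(\Lambda)$ \cite{FMY}. Let $P_\lambda$ be the characteristic function of the set of paths beginning with $\lambda$. The $P_\lambda$ span $C_c(\Omega,\Z)$, and $P_\lambda P_\mu$ is a finite sum of $P_\nu$'s with $d(\nu)=d(\lambda)\vee d(\mu)$. Hence
\[
R=\operatorname{span}_\Z\{P_\lambda:d(\lambda)\le(1,\dots,1)\}
\]
is a ring. If $f\in R_F$, then $f$ is a finite sum of products $P_\mu f$ with $d(\mu)=\eps_F$. So $R_F$ is spanned by the $P_\lambda$ with $\eps_F\le d(\lambda)\le(1,\dots,1)$. Since $T^{d(\mu)}P_{\mu\nu}=P_\nu$, it follows that $R$ is a row ring.

If $\Lambda$ is row-finite with no sources, then every $U^n$ equals $\Omega$, and the vertex projections already span a row ring $\Z\Lambda^0$. On it $T_i=A_i^t$, where $A_i(v,w)=|v\Lambda^{\eps_i}w|$. The Koszul complex is then that of Evans \cite{Ev}, which computes the homology of $G_\sigma$ \cite{FKPS}.
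\end{example}

We next unfold $\Kos(R)$ over $\Z^k$. Let $\hKos_q(R)=\bigoplus_{|F|=q}\bigoplus_{n\in\Z^k}R_F$, with
\[
\partial f[F,n]=\sum_{i\in F}\epsilon(i,F)\big(f[F\setminus i,n]-(T_if)[F\setminus i,n+\eps_i]\big).
\]
Translation in $n$ makes this a complex of induced $\Z^k$-modules whose coinvariants are $\Kos(R)$. Put $M=H_0(\hKos(\Rmax))$. Thus $M$ is the quotient of $C_c(\Omega\times\Z^k,\Z)$ by the relations
\begin{equation}\label{rel}
f[\emptyset,n]=(T^af)[\emptyset,n+a],\qquad a\in\N^k,\ f\in C_c(U^a,\Z).
\end{equation}

\begin{proposition}\label{resolution}
For every row ring $R$, the complex $\hKos(R)$ is a resolution of $M$. Consequently $H_q(R)\cong H_q(\Z^k,M)$. Moreover, $H_k(R)$ is a free abelian group.
\end{proposition}

\begin{proof}
For $I\subset\{1,\dots,k\}$ let $\mathcal D_I(R)=\bigoplus_{F\subset I}R_F$, with differential the alternating sum of the inclusions.

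We first show that $\mathcal D_I(R)$ is exact in positive degrees. Let $z=(f_F)$ be a cycle of positive degree. Let $W$ run over the atoms of the finite Boolean ring generated by the nonzero level sets of the $f_F$. Then $1_W\in R$ and $z=\sum_W1_Wz$. Each $1_Wz$ is a cycle in the subcomplex $\bigoplus_{F\subset I_W}\Z1_W$, where $I_W=\{i\in I:W\subset U_i\}$. This is the augmented chain complex of a simplex, so $1_Wz$ is a boundary.

Next, $H_0(\mathcal D_I(R))=R/\sum_{i\in I}R_{\{i\}}$ injects into $H_0(\mathcal D_I(\Rmax))$. Indeed, suppose $f\in R$ is supported in $\bigcup_{i\in I}U_i$. By (R1) and compactness, its support is covered by finitely many disjoint sets $W$ with $1_W\in R$, each contained in some $U_i$ with $i\in I$. So $f=\sum1_Wf$ lies in $\sum_{i\in I}R_{\{i\}}$.

For $L\in\Z^k$ and $s\in\Z$, let $\hKos^{L,s}(R)$ be the subcomplex spanned by the $f[F,n]$ with $n+\eps_F\le L$ and $|n|\ge s$. It is zero for $s>|L|$, and
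\[
\hKos^{L,s}(R)/\hKos^{L,s+1}(R)=\bigoplus_{n\le L,\ |n|=s}\mathcal D_{I(n)}(R),
\qquad I(n)=\{i:n_i<L_i\}.
\]
By descending induction on $s$, the complex $\hKos^{L,s}(R)$ is exact in positive degrees, and its $H_0$ injects into that of $\hKos^{L,s}(\Rmax)$. These subcomplexes form a directed family with union $\hKos(R)$. So $\hKos(R)$ is exact in positive degrees and $H_0(\hKos(R))\to M$ is injective. This map is onto by (R3) and \eqref{rel}.

Induced modules are acyclic, which gives $H_q(R)\cong H_q(\Z^k,M)$. Finally, $H_k(R)$ is a subgroup of the group of bounded integer functions on $\Omega$, which is free by N\"obeling's theorem \cite{No}.
\end{proof}

\section{$K$-theory for actions of $\N^k$.}

On $\widehat\Omega=\Omega\times\Z^k$ define partial maps $\tau^a(x,n)=(\sigma^ax,n+a)$, and call $n$ the \emph{level} of $(x,n)$. The skew product of $G_\sigma$ by its degree cocycle is the \'etale equivalence relation
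\[
\widehat G=\{(\xi,\eta):\tau^a\xi=\tau^b\eta\text{ for some }a,b\in\N^k\}.
\]
Translation of levels gives an action $\beta$ of $\Z^k$ on $B=C^*(\widehat G)$. The groupoid $\widehat G\rtimes\Z^k$ is the product of $G_\sigma$ with the full equivalence relation on $\Z^k$, so
\begin{equation}\label{takai}
B\rtimes_\beta\Z^k\cong\OO_\sigma\otimes\mathcal K(\ell^2\Z^k).
\end{equation}

By a \emph{system of matrix units} we mean a finite family $\E=\{E^\alpha_{ij}\}$ of nonempty compact open bisections of $\widehat G$ that multiply like the matrix units of $\bigoplus_\alpha M_{n_\alpha}(\C)$. Let $\mathcal S_\E$ be the set of bisections that are unions of members of $\E$. The sets $U^n$ need not be closed, so the next lemma requires an argument.

\begin{lemma}\label{locfin}
Every finite set of compact open bisections of $\widehat G$ is contained in some $\mathcal S_\E$.
\end{lemma}

\begin{proof}
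Let $Q$ be the union of the given bisections and their inverses, sources and ranges. We first bound the size of the classes of the equivalence relation generated by $Q$.

A \emph{move} is a pair $(W,a)$, where $a\neq0$ and $W\subset U^a\times\{m\}$ is compact open. It takes $\xi\in W$ to $\tau^a\xi$, starts at level $m$, and ends at level $m+a$. By compactness, there is a finite set of moves that generates an equivalence relation containing $Q$. Choose $L\in\Z^k$ above all their end levels.

Enlarge this set as follows. Whenever $(W,a)$ and $(W',a')$ start at the same level $m$ and $a'\not\le a$, add the move
\[
\big(\tau^a(W\cap W'),\ (a\vee a')-a\big).
\]
This is a move because $U^a\cap U^{a'}=U^{a\vee a'}$. It starts strictly above $m$ and ends at a level at most $L$. Only finitely many levels can occur, so on treating them in order of increasing $|m|$ we arrive at a finite set of moves closed under this operation.

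Now the results of any two moves applied to $\xi$ lead, by at most one further move each, to the common point $\tau^{a\vee a'}\xi$. Chains of moves have bounded length, since moves raise the level. By Newman's lemma \cite{Ne}, every equivalence class contains a point to which all its points lead. Each move is boundedly finite-to-one, being a local homeomorphism on a compact set. Hence the classes have bounded size.

It follows that the subgroupoid generated by $Q$ equals $Q^j$ for some $j$, and so is compact and open. A compact principal ample groupoid is a finite disjoint union of groupoids $W\times\{1,\dots,n\}^2$ with $W$ compact open; see \cite[Lemma 3.4]{GPS}, whose argument does not need metrizability. A sufficiently fine partition of each $W$ gives $\E$.
\end{proof}

Thus the $\mathcal S_\E$ form a directed family whose union is the inverse semigroup $\mathcal S$ of all compact open bisections. Likewise $B$ is the direct limit of the finite-dimensional algebras $B_\E$ spanned by the characteristic functions of the members of $\E$.

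Following \cite{Li}, let $\mathcal P(\mathcal S)$ be the following groupoid. Its objects are finite tuples $(W_j)$ of compact open subsets of $\widehat\Omega$. A morphism $(W_j)\to(W_i')$ is a matrix $(Z_{ij})$ over $\mathcal S$ with $W_j=\bigsqcup_is(Z_{ij})$ and $W'_i=\bigsqcup_jr(Z_{ij})$. Concatenation makes $\mathcal P(\mathcal S)$ a permutative category, on which $\Z^k$ acts strictly. Let $Y$ be its group completion, a connective spectrum with an action of $\Z^k$.

\begin{proposition}\label{core}
The spectrum $Y$ is a filtered colimit of finite wedges of copies of $\Sph$, and $\pi_0Y\cong M$ as a $\Z^k$-module. There is a $\Z^k$-equivariant equivalence of $KU$-modules $KU\wedge Y\to K(B)$.
\end{proposition}

\begin{proof}
Define $\mathcal P(\mathcal S_\E)$ and $Y_\E$ in the same way, using only sets in $\mathcal S_\E$. By Lemma \ref{locfin}, $Y$ is the filtered colimit of the $Y_\E$. An object $(W_j)$ of $\mathcal P(\mathcal S_\E)$ determines, for each block $\alpha$, the finite set $\{(j,i):E^\alpha_{ii}\subset W_j\}$, and morphisms correspond to families of bijections of these sets. So (K3) gives $Y_\E\simeq\bigvee_\alpha\Sph$, with the $E^\alpha_{11}$ as generators.

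The group $\pi_0Y$ is the quotient of $C_c(\widehat\Omega,\Z)$ by the relations $1_{r(Z)}=1_{s(Z)}$ for $Z\in\mathcal S$. Every $Z$ is a finite disjoint union of bisections $(\tau^b|_{W'})^{-1}\tau^a|_W$, so these relations are equivalent to \eqref{rel}. Hence $\pi_0Y=M$.

Let $B^+$ be $B$ with a unit adjoined. Sending $(W_j)$ to $\operatorname{diag}(1_{W_j})$ and $(Z_{ij})$ to $(1_{Z_{ij}})$ defines a permutative functor into the groupoid of idempotent matrices over $B^+$. By (K2) we get a map
\[
Y\longrightarrow K(B^+)\longrightarrow K(B^+)/K(\C)\simeq K(B),
\]
which extends to a module map $KU\wedge Y\to K(B)$. The construction is natural in the pair $(\mathcal S,B)$. It is therefore equivariant, and it is the colimit of the corresponding maps $KU\wedge Y_\E\to K(B_\E)$. Each of these is a map of free $KU$-modules taking a basis to the classes of the minimal projections, one in each block. So each is an equivalence.
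\end{proof}

\begin{theorem}\label{spectrum}
Let $R$ be a row ring for $\sigma$, and let $X=Y_{h\Z^k}$ be the homotopy orbit spectrum. Then $X$ is connective and finite-dimensional, and
\begin{enumerate}
\item[(i)] $H_q(X;\Pi)\cong H_q(\Kos(R)\otimes\Pi)$ for every abelian group $\Pi$;
\item[(ii)] $K(\OO_\sigma)\simeq KU\wedge X$.
\end{enumerate}
Both identifications are equivariant for automorphisms of the system that preserve $R$. If $\Omega$ is compact, then $[1]\in K_0(\OO_\sigma)$ corresponds, up to sign, to the image of $1[\emptyset,0]\in\pi_0Y$.
\end{theorem}

\begin{proof}
By Proposition \ref{core}, $M$ is torsion-free and $H_*(Y;\Pi)$ is $M\otimes\Pi$, concentrated in degree $0$. Hence $H_q(X;\Pi)=H_q(\Z^k,M\otimes\Pi)$. By Proposition \ref{resolution} and flatness, $\hKos(R)\otimes\Pi$ resolves $M\otimes\Pi$ by induced modules. This proves (i). A connective spectrum with bounded homology is equivalent to a finite-dimensional one.

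Let $\alpha$ be an automorphism of a $C^*$-algebra $D$. Its mapping torus is the pullback of the surjection $C([0,1],D)\to D\oplus D$ along $(\mathrm{id},\alpha):D\to D\oplus D$. By (K1), the $K$-theory spectrum of the mapping torus is the homotopy equalizer of $\mathrm{id}$ and $\alpha$ on $K(D)$. This is $\Sigma^{-1}K(D)_{h\Z}$, naturally in $(D,\alpha)$. Applying this $k$ times to
\[
B_\beta=\{f\in C(\mathbb R^k,B):f(t+n)=\beta_n(f(t))\text{ for } n\in\Z^k\}
\]
gives
\[
\Sigma^kK(B_\beta)\simeq K(B)_{h\Z^k}\simeq (KU\wedge Y)_{h\Z^k}\simeq KU\wedge X .
\]
On the other hand, $B\rtimes_\beta\Z^k$ is Morita equivalent to $B_\beta\rtimes\mathbb R^k$. So Connes' Thom isomorphism gives a natural equivalence $K(B\rtimes_\beta\Z^k)\simeq\Sigma^kK(B_\beta)$. Under it, the inclusion of $B$ corresponds up to sign to the inclusion of the ideal $C_0((0,1)^k,B)$; see \cite[\S\S10.2--10.4]{Bl}. Together with \eqref{takai}, this gives (ii) and the statement about the unit. Every step is natural for automorphisms.
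\end{proof}

\section{The maps $(I-T_i)$ and the $K$-theory of $\OO_\sigma$.}

\begin{theorem}\label{main}
Let $\sigma$ be a system of rank $k$, let $R$ be a row ring for it, and put $N=\lfloor (k+1)/2\rfloor!\,$. Then
\begin{enumerate}
\item[(i)] $K_0(\OO_\sigma)\otimes\Z[1/N]\cong\bigoplus_{q\text{ even}}H_q(R)\otimes\Z[1/N]$, and
\item[(ii)] $K_1(\OO_\sigma)\otimes\Z[1/N]\cong\bigoplus_{q\text{ odd}}H_q(R)\otimes\Z[1/N]$.
\end{enumerate}
In particular, \eqref{star} holds after localizing at any prime $p$ with $k\le2p-2$.
\end{theorem}

\begin{proof}
Put $H_q=H_q(R)\otimes\Z[1/N]$. Let $E$ and $\bar E$ be the Atiyah-Hirzebruch spectral sequences of $X$ for the theories $\Sph[1/N]$ and $KU[1/N]$. The unit $\Sph\to KU$ induces a map $\iota:E\to\bar E$. We record three facts about the second pages.
\begin{enumerate}
\item[(1)] $E^2_{q,0}=\bar E^2_{q,0}=H_q$, and $\iota$ is the identity there. This group vanishes unless $0\le q\le k$.
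\item[(2)] $\iota$ is zero on $E^2_{q,t}$ for $t>0$, because $\pi_t\Sph[1/N]$ is finite and $\pi_tKU[1/N]$ is torsion-free.
\item[(3)] $E^2_{q,t}=0$ for $0<t<k-1$. This follows from (K4), since a prime not dividing $N$ satisfies $2p-3\ge k-1$.
\end{enumerate}

We show by induction on $r\geq2$ that the differential $\bar d_r$ vanishes. By Bott periodicity it suffices to consider $\bar d_rx$ for $x\in H_q$ in row $0$, and we may assume $r\le q\le k$. For $s<r$ the differential $d_sx$ lies in row $s-1<k-1$ of $E$, so it vanishes by (3). Thus $x$ survives to $E^r$, and $\bar d_rx=\iota d_rx=0$ by (2).

Consequently $KU_j(X)[1/N]$ has a finite filtration whose quotients are the $H_q$ with $q\equiv j\pmod2$. By periodicity, it remains to split each of the surjections
\[
F_q\,KU_q(X)[1/N]\longrightarrow H_q ,\qquad 0\le q\le k .
\]
For $q=k$ this is possible because $H_k$ is a free $\Z[1/N]$-module, by Proposition \ref{resolution}.

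Let $q<k$. By (3), no differential of $E$ is nonzero on $E_{q,0}$, so the Hurewicz map $\pi_q(X)[1/N]\to H_q$ is onto. Again by (3), its kernel is zero unless $q=k-1>0$, in which case it is $E^\infty_{0,q}$. By (2), this kernel maps to zero in $\bar E^\infty_{0,q}=F_0\,KU_q(X)[1/N]$. Therefore the map
\[
\pi_q(X)[1/N]\longrightarrow F_q\,KU_q(X)[1/N]
\]
factors through $H_q$, and by (1) the resulting map is a splitting. The theorem now follows from Theorem \ref{spectrum}.
\end{proof}

For $k=1$ and the ring of Example \ref{exEL}, this is \cite[Theorem 4.5]{EL2}. For $k=2$ it gives
\[
K_0(\OO_\sigma)\cong\coker\partial_1\oplus\ker\partial_2,\qquad K_1(\OO_\sigma)\cong\ker\partial_1/\ima\partial_2 ,
\]
in particular for all finitely aligned $2$-graphs. For $k=3,4$ only the prime $2$ is inverted, and for $k=5,6$ only $2$ and $3$.

\begin{example}
Let $\Lambda$ be a $2$-graph with one vertex, infinitely many edges $e$ of the first colour, $n\geq2$ edges $f$ of the second colour, and arbitrary factorization rules. It is finitely aligned but not row-finite. In the ring $R$ of Example \ref{exgraph} we have $1=\sum_fP_f$ and $P_e=\sum_fP_{ef}$. The $P_f$ and $P_{ef}$ together form a basis of $R=R_{\{2\}}$, and the $P_{ef}$ form a basis of $R_{\{1\}}=R_{\{1,2\}}$.

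The map $I-T_1$ sends $P_{ef}$ to $P_{ef}-P_f$. So it is injective, and its cokernel is free on the $P_f$. On this cokernel $T_2$ is the $n\times n$ matrix of ones. Hence $K_0(C^*(\Lambda))=\Z/(n-1)$ and $K_1(C^*(\Lambda))=0$.
\end{example}

\section{Examples at the small primes.}

Recall that the \emph{skeleton} of a $k$-graph is its coloured graph of edges. It carries the same information as the matrices $A_1,\dots,A_k$.

\begin{theorem}\label{sharp}
Let $p$ be a prime and let $k\ge2p-1$. There are finite $k$-graphs $\Lambda_0$ and $\Lambda_1$, with the same skeleton and $2^{p-1}$ vertices, such that
\begin{enumerate}
\item[(i)] $C^*(\Lambda_0)$ and $C^*(\Lambda_1)$ are simple and purely infinite;
\item[(ii)] their $K$-groups are not isomorphic, even after localizing at $p$; and
\item[(iii)] formula \eqref{star} fails for $\Lambda_1$, even after localizing at $p$.
\end{enumerate}
\end{theorem}

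We distinguish the algebras by the vector space
\[
V(D)=K_0(D;\Z/p)\oplus K_1(D;\Z/p)
\]
over $\Fp$. By the universal coefficient theorem,
\[
\dim V(D)=\dim(K_*(D)\otimes\Fp)+\dim\operatorname{Tor}(K_*(D),\Fp).
\]
So this dimension depends only on the $K$-groups localized at $p$. If \eqref{star} holds at $p$ for $\OO_\sigma$, then $\dim V(\OO_\sigma)$ is the total dimension of the homology of $\Kos(R)\otimes\Fp$.

We begin in rank two. Let $C_p=\langle t\rangle$ be cyclic of order $p$, fix a faithful character $\chi$ of $C_p$, and put
\[
\nu=1+t+\dots+t^{p-1},\qquad
J=\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad
E=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
\]
Given positive integers $n\equiv n'\equiv1\pmod p$, consider
\[
A=I+n\nu J+(t-1)E,\qquad A'=I+n'\nu J .
\]
These symmetric matrices have entries in $\N[C_p]$, and they commute because $(t-1)\nu=0$.

Form a two-coloured graph on two vertices, with edges labelled by $C_p$. The number of edges of the first colour from $w$ to $v$ with label $g$ is the coefficient of $g$ in $A(v,w)$, and $A'$ determines the second colour in the same way. Since $AA'=A'A$, there is a bijection between the two kinds of two-coloured paths of length two that preserves range, source and the product of the labels. Any such bijection defines a $2$-graph $\Gamma(n,n')$ \cite[\S6]{KP}, and the labels extend to a functor $c:\Gamma(n,n')\to C_p$. The adjacency matrices are $I+pnJ$ and $I+pn'J$.

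\begin{lemma}\label{ranktwo}
Let $D=C^*(\Gamma(n,n'))$, and let $\gamma$ be the automorphism of $D$ given by $\gamma(s_\lambda)=\chi(c(\lambda))s_\lambda$. Then $\dim V(D)=8$, and $\gamma$ acts nontrivially on $V(D)$.
\end{lemma}

\begin{proof}
Modulo $p$, the Koszul complex of $\Gamma(n,n')$ has zero differential and total dimension $8$. So $\dim V(D)=8$ by Theorem \ref{main}.

Let $\widetilde\Gamma$ be the skew product of $\Gamma(n,n')$ by $c$. Then $\widetilde D=C^*(\widetilde\Gamma)$ is isomorphic to $D\rtimes_\gamma\Z/p$, with the dual action given by the deck transformations \cite[Corollary 5.3]{KP}. Since $\gamma^p=\mathrm{id}$, the algebra $D\rtimes_\gamma\Z$ is the mapping torus of a generator of this dual action \cite[\S10.3]{Bl}. Computing $\dim V(D\rtimes_\gamma\Z)$ by the Pimsner-Voiculescu sequence, and again by the sequence of the mapping torus, gives
\[
2\dim\ker\big(1-\gamma\text{ on }V(D)\big)=2\dim\ker\big(1-t\text{ on }V(\widetilde D)\big).
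\]
It therefore suffices to show that the kernel on the right has dimension at most $7$.

Let $P=\Fp[C_p]=\Fp[u]/(u^p)$, where $u=t-1$. In $P$ we have $\nu=u^{p-1}$ and $u\nu=\nu^2=0$. For a finite $P$-module $W$ put
\[
\mu(W)=\dim\ker(u\text{ on }W)=\dim W/uW .
\]
This number does not increase on passing to submodules or quotients, and it is subadditive in extensions.

Let $h_q$ be the homology of the Koszul complex of $\widetilde\Gamma$ modulo $p$. By Theorem \ref{spectrum} and the Atiyah-Hirzebruch spectral sequence for $KU/p$, the $P$-module $V(\widetilde D)$ has a filtration whose three quotients are subquotients of $h_0$, $h_1$ and $h_2$. Hence
\[
\mu(V(\widetilde D))\le\mu(h_0)+\mu(h_1)+\mu(h_2).
\]

The complex in question is the Koszul complex of $A-I=\nu J+uE$ and $A'-I=\nu J$ on $P^2$. Subtracting the second operator from the first does not change its isomorphism class. So we may take it to be
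\[
P^2\xrightarrow{\ \partial_2\ }P^2\oplus P^2\xrightarrow{\ \partial_1\ }P^2,\qquad
\partial_2x=(-\nu Jx,\,uEx),\quad \partial_1(a,b)=uEa+\nu Jb .
\]
Clearly $\mu(h_0)\le2$, $\mu(h_2)\le2$ and $\mu(\ker\partial_1)\le4$.

Choose $x\in\Fp^2$ with $(JE-EJ)x\ne0$, and suppose that $\partial_2x=u(a,b)$. Then $a\equiv-u^{p-2}Jx$ and $b\equiv Ex$ modulo $\nu P^2$, so
\[
\partial_1(a,b)=\nu(JE-EJ)x\neq0 .
\]
Thus $\partial_2x$ is a boundary that does not lie in $u\ker\partial_1$. It follows that
\[
\mu(h_1)=\dim\ \ker\partial_1/(u\ker\partial_1+\ima\partial_2)\le3,
\]
and so $\mu(V(\widetilde D))\le7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Dirichlet's theorem there are distinct primes $\ell_1,\dots,\ell_k$ congruent to $1+2p$ modulo $2p^2$. Write $\ell_i=1+2pn_i$, so that $n_i\equiv1\pmod p$. Let
\[
\Gamma=\prod_{j=1}^{p-1}\Gamma(n_{2j-1},n_{2j}),
\]
a graph of rank $2p-2$, and let $c:\Gamma\to C_p$ be the product of the label functors. Then $D=C^*(\Gamma)$ is the tensor product of the algebras $D_j$ of Lemma \ref{ranktwo}. The automorphism $\gamma(s_\lambda)=\chi(c(\lambda))s_\lambda$ of $D$ is the tensor product of their automorphisms $\gamma_j$.

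We have $V(D)\cong\bigotimes_jV(D_j)$ equivariantly. For $p=2$ there is only one factor. For odd $p$ this is the natural K\"unneth isomorphism modulo $p$ for algebras in the bootstrap class \cite{Sch}. In particular $\dim V(D)=8^{p-1}$.

On $V(D_j)$ the operator $\delta_j=\gamma_j-1$ is nilpotent, and it is nonzero by Lemma \ref{ranktwo}. Choose $x_j$ with $\delta_jx_j\ne0$ and $\delta_j^2x_j=0$. Expanding $\gamma=\prod_j(1+\delta_j)$ gives
\[
(\gamma-1)^{p-1}(x_1\otimes\dots\otimes x_{p-1})=(p-1)!\ \delta_1x_1\otimes\dots\otimes\delta_{p-1}x_{p-1}\ne0 .
\]
Since we are in characteristic $p$, this says that
\begin{equation}\label{norm}
1+\gamma+\dots+\gamma^{p-1}\neq0\quad\text{on }V(D).
\end{equation}

We now add one more colour. For a nonempty finite $C_p$-set $S$, let $\Gamma_S$ consist of the pairs $(\lambda,w)$, where $\lambda\in\Gamma$ and $w$ is a finite word in $S$. Give $(\lambda,w)$ the range and source of $\lambda$ and the degree $(d(\lambda),\operatorname{length}w)$. Define
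\[
(\lambda,w)(\lambda',w')=\big(\lambda\lambda',\ (c(\lambda')^{-1}w)\,w'\big),
\]
where $C_p$ acts on words letter by letter. This is a $(2p-1)$-graph. Its skeleton is that of $\Gamma$ with $|S|$ loops of the new colour at every vertex, so the skeleton depends only on $|S|$.

The Cuntz-Krieger relations say that $C^*(\Gamma_S)$ is universal for a unital representation of $D$ together with isometries $w_a$, $a\in S$, such that
\[
\textstyle\sum_aw_aw_a^*=1,\qquad s_\lambda w_a=w_{c(\lambda)a}\,s_\lambda .
\]
These relations imply $s_\lambda^*w_a=w_{c(\lambda)^{-1}a}\,s_\lambda^*$. So $C^*(\Gamma_S)$ is the Cuntz-Pimsner algebra of the module $\C^S\otimes D$, on which $s_\lambda$ acts on the left by $\pi(c(\lambda))\otimes s_\lambda$, with $\pi$ the permutation representation.

If $\pi$ contains $\chi^j$ with multiplicity $m_j$, then this bimodule acts on $V(D)$ by $\sum_jm_j\gamma^j$. Pimsner's exact sequence \cite[Theorem 4.9]{Pi}, with coefficients in $\Z/p$, gives
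\[
\dim V(C^*(\Gamma_S))=2\dim\ker\Big(1-\sum_jm_j\gamma^j\text{ on }V(D)\Big).
\]
Let $S_0$ consist of $p+1$ fixed points, and let $S_1$ consist of one free orbit and one fixed point. For $S_0$ the operator above is $-p$, which is zero. For $S_1$ it is $-(1+\gamma+\dots+\gamma^{p-1})$, which is nonzero by \eqref{norm}. Hence
\[
\dim V(C^*(\Gamma_{S_1}))<\dim V(C^*(\Gamma_{S_0}))=2\cdot8^{p-1}.
\]

For $j=0,1$ let $\Lambda_j$ be the product of $\Gamma_{S_j}$ with the one-vertex $1$-graphs having $\ell_{2p},\dots,\ell_k$ loops. (There are no such factors if $k=2p-1$.) Since $\ell_i\equiv1\pmod p$, tensoring with $\OO_{\ell_i}$ doubles $\dim V$. Therefore
\[
\dim V(C^*(\Lambda_1))<\dim V(C^*(\Lambda_0))=2^{k+p-1},
\]
which proves (ii). All the adjacency matrices are congruent to $I$ modulo $p$. So the common Koszul complex has zero differential modulo $p$, and its total dimension is $2^k\cdot2^{p-1}$. This proves (iii).

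It remains to prove (i). Both graphs are strongly connected. A finite strongly connected $k$-graph is aperiodic unless $\sigma^m=\sigma^n$ on its whole path space for some $m\ne n$ \cite[\S5]{aHLRS}. Here the $i$th adjacency matrix has constant column sum $r_i$, where $r_{2p-1}=p+1$ and $r_i=\ell_i$ otherwise. So $\sigma^m$ is exactly $\prod_ir_i^{m_i}$-to-one. The $r_i$ are pairwise coprime and greater than $1$, so this number determines $m$, and both graphs are aperiodic. Their algebras are thus simple \cite[Proposition 4.8]{KP}. They are purely infinite because every vertex carries a loop with an entrance \cite[Proposition 8.8]{Si}.
\end{proof}

\begin{example}
For $p=2$ and $k=3$ we may take $\ell_1=5$ and $\ell_2=13$. We obtain two $3$-graphs with matrices
\[
\begin{pmatrix}3&2\\2&3\end{pmatrix},\qquad
\begin{pmatrix}7&6\\6&7\end{pmatrix},\qquad
\begin{pmatrix}3&0\\0&3\end{pmatrix},
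\]
whose algebras are unital Kirchberg algebras with different $K$-groups. In the first, the three loops of the last colour commute with all other edges. In the second, two of these loops are exchanged whenever they pass an edge labelled $t$.
\end{example}

\section{Examples with one vertex.}

The graphs of Theorem \ref{sharp} have at least two vertices, and this cannot be avoided when there are at least two edges of each colour.

\begin{theorem}\label{onevertex}
Let $\Lambda$ be a $k$-graph with one vertex and $n_i$ edges of colour $i$, where $2\le n_i<\infty$. Put $\OO=\OO_{n_1}\otimes\dots\otimes\OO_{n_k}$. Then
\[
\big(K_0(C^*(\Lambda)),[1],K_1(C^*(\Lambda))\big)\cong\big(K_0(\OO),[1],K_1(\OO)\big),
\]
and \eqref{star} holds for $\Lambda$. If $C^*(\Lambda)$ is simple, then $C^*(\Lambda)\cong\OO$.
\end{theorem}

\begin{proof}
Put $n=n_1\cdots n_k$. Proposition \ref{resolution}, applied to the row ring $\Z1$, shows that $M=\Z[1/n]$. Here $1[\emptyset,0]$ corresponds to $1$, and translation by $\eps_i$ is multiplication by $1/n_i$. By Proposition \ref{core}, $Y$ is connective and its homology is $\Z[1/n]$ in degree $0$. So the class $1\in\pi_0Y$ induces an equivalence $\Sph[1/n]\to Y$.

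The space of self-equivalences of $\Sph[1/n]$ is $GL_1(\Sph[1/n])$. Hence the action of $\Z^k$ on $Y$ is classified by a pointed map $\mathbb T^k=B\Z^k\to BGL_1(\Sph[1/n])$. The action on the $KU$-module $KU\wedge Y$ is classified by its composite with
\[
\iota:BGL_1(\Sph[1/n])\longrightarrow BGL_1(KU[1/n]),
\]
which is a map of infinite loop spaces; see \cite{ABGHR}. For $q\geq2$, the map induced by $\iota$ on $\pi_q$ is $\pi_{q-1}\Sph[1/n]\to\pi_{q-1}KU[1/n]$. This is zero, because its source is finite and its target is torsion-free.

The projections $\mathbb T^k\to\mathbb T^F\to S^{|F|}$ split $\mathbb T^k$ stably into a wedge of spheres. So for an infinite loop space $Z$, the group of pointed homotopy classes of maps $\mathbb T^k\to Z$ is $\bigoplus_{F\ne\emptyset}\pi_{|F|}Z$, naturally for infinite loop maps. The components with $|F|=1$ are the restrictions to the coordinate circles. For our composite these are the units $1/n_i$, and all the other components vanish.

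Thus the $KU$-module $KU\wedge Y$, with its action of $\Z^k$ and its generator $1$, depends up to equivalence only on $n_1,\dots,n_k$. By Theorem \ref{spectrum}, so do the $K$-groups of $C^*(\Lambda)$ and the class of the unit. (The sign there is harmless, since $-1$ is an automorphism of $K_0$.) Comparing $\Lambda$ with the product of one-vertex $1$-graphs, whose algebra is $\OO$, proves the first assertion.

The Koszul complex is also the same as for the product graph, for which \eqref{star} is known \cite{Ma16}. Explicitly, put $g=\gcd(n_1-1,\dots,n_k-1)$. Then $H_q=(\Z/g)^{\binom{k-1}{q}}$, and for $k\ge2$ both $K$-groups are $(\Z/g)^{2^{k-2}}$.

Finally, if $C^*(\Lambda)$ is simple, then it is a unital Kirchberg algebra satisfying the UCT \cite{KP,Si}. The Kirchberg-Phillips theorem \cite{Ph} gives $C^*(\Lambda)\cong\OO$.
\end{proof}

\begin{remark}
At the primes $p\le(k+1)/2$, Theorem \ref{spectrum} still describes the $K$-theory exactly, and Theorem \ref{sharp} shows that the answer involves the factorization rules. We have not reduced this dependence to a combinatorial formula. The first case to consider is the $2$-primary $K$-theory of a finite $3$-graph.
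\end{remark}

\end{document}
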